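\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\der}{\partial}
\newcommand{\om}{\Omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\df}{\mathfrak{d}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\II}{\mathcal{I}}

\begin{document}

\title[Perfect shielding in EIT]{Perfect shielding in EIT: boundary measurements
do not determine the size of a measurable inclusion}
\author{Claude}
\date{Autonomous unpublished manuscript}
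\keywords{Inverse boundary problems, size estimates, non-uniqueness, cloaking}
\subjclass[2020]{Primary 35R30; Secondary 35R05, 35B60, 35B27}

\begin{abstract}
We consider a body of unit conductivity in $\RR^n$, $n\geq3$, containing a
measurable inclusion of known constant conductivity $k\in(0,\infty)$. Given any
compact part $K$ of the body, and any sufficiently large or sufficiently small
$k$, we construct an inclusion disjoint from $K$ for which every electrostatic
potential is constant near $K$. Thus two isotropic conductors of finite contrast
can hide an arbitrary object, exactly, from all boundary measurements. In
particular the Neumann-to-Dirichlet map determines neither a measurable inclusion
nor its volume: an inclusion filling almost none of the body and one filling
almost all of it can have the same map. We also obtain a uniformly elliptic
equation in $\RR^n$ whose only entire solutions are the constants. The proof rests
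on an exact realization theorem for any finite number of Cauchy data.
\end{abstract}
\maketitle

\section{Introduction}\label{sec1}

In electrical impedance tomography (EIT) one drives currents through the surface
of a body $\om\subset\RR^n$, records the resulting voltages, and tries to infer
what the body contains. In the basic model the conductivity is equal to one
except on an unknown set $D$, where it takes a known value $k\neq1$:
\[
\gamma_D=\chi_{\om\setminus D}+k\chi_D .
\]
A boundary current $h\in H^{-1/2}(\der\om)$ of zero mean generates the potential
$u\in H^1(\om)$ given by
\begin{equation}\label{neumann}
\left\{\begin{array}{rcll}
\dv(\gamma\nabla u)&=&0&\text{in }\om,\\
\gamma\nabla u\cdot\nu&=&h&\text{on }\der\om,\\
\int_{\der\om}u&=&0,&
\end{array}\right.
\end{equation}
with $\gamma=\gamma_D$. The Neumann-to-Dirichlet map
$\Lambda_D:h\mapsto u|_{\der\om}$ records all possible measurements.

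Often the quantity of interest is the volume $|D|$. It is known from
\cite{KSS}, \cite{AR} and \cite{ARS} that one measurement bounds $|D|$ from both
sides, and in \cite{ARS} the set $D$ need only be measurable. Beretta, Francini
and Vessella \cite{BFV} extended this to certain complex admittivities and to
inclusions which reach the boundary. Their estimates read
\begin{equation}\label{size}
C_1\left|\frac{\delta W}{W_0}\right|\leq\frac{|D|}{|\om|}\leq
C_2\left|\frac{\delta W}{W_0}\right|^{1/p},
\end{equation}
where $W_0$ is the power absorbed by the body without the inclusion and
$\delta W$ is the change of power caused by the inclusion. See \cite{CNW} for
anisotropic complex backgrounds and \cite{KKM} for bounds from two measurements.

Two questions lie behind these results. The first is whether the gap between the
two sides of \eqref{size} is only due to a shortage of data: do \emph{all}
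measurements determine a measurable inclusion, or at least its volume? The second
concerns the background medium. The upper bound in \eqref{size} comes from unique
continuation, and the background is therefore taken to be Lipschitz continuous.
Does any upper bound survive in a bounded measurable background, if one is free to
use all currents? The answer to the first question is positive in the plane, by
the theorem of Astala and P\"aiv\"arinta \cite{AP}. It is also positive in every
dimension for Lipschitz inclusions with connected complement, by the theorem of
Isakov \cite{I}.

We show that for $n\geq3$ both questions have a negative answer. Given a compact
set $K\subset\om$, and provided the contrast is large enough, we construct
$D\subset\om\setminus K$ such that \emph{every} solution of
$\dv(\gamma_D\nabla u)=0$ in $\om$ is constant near $K$. No current applied at the
boundary ever enters $K$, and the material in $K$ can be changed at will.

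Let us compare this with earlier counterexamples. Pli\'s \cite{P} and Miller
\cite{M} found uniformly elliptic equations for which \emph{some} nontrivial
solution vanishes on an open set. Miller's example was used in \cite{DKN} to
obtain non-uniqueness with partial data. Exact cloaks were introduced by
Greenleaf, Lassas and Uhlmann \cite{GLU}. They are anisotropic and degenerate, and
their uniformly elliptic regularizations hide an object only approximately
\cite{KSVW}. The closest result to ours is the recent failure of uniqueness in
Calder\'on's problem for bounded measurable scalar conductivities in dimension
three \cite{O}, see also \cite{R}. There two conductivities with the same boundary
map are built from nested copies of a block on which two Cauchy data are
prescribed. We too iterate blocks with prescribed Cauchy data, but we must
prescribe an arbitrary finite number of them, and no result of those papers is
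used. To our knowledge it was not known that a uniformly elliptic conductivity,
even an anisotropic one, can shield an open set, nor that uniqueness fails for two
known constant phases.

The proof has two ingredients:
\begin{itemize}
\item an exact realization theorem for finitely many Cauchy data on a cube;
\item a resistor network on a Whitney decomposition, which accounts for all
solutions although it has finitely many degrees of freedom in each cube.
\end{itemize}
For the first one we start from an idea of Camar-Eddine and Seppecher \cite{CS}:
in dimension $n\geq3$ wires need not meet, so a network of nonlocal resistors can
be approximated by conductivities. The contrast blows up as the error tends to
zero. To reach zero error at finite contrast, we approximate only in the core of a
cube and pass the error on to a layer of small cubes along its boundary. On a small
cube all the potentials are nearly affine, so that they can no longer be told
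apart. We therefore mark each potential by a small oscillation, which we call a
tag. The data of the small cubes then belong to one fixed compact class, and the
step can be repeated indefinitely with the same contrast.

The main theorems are stated in Section \ref{sec2}. Section \ref{sec3} introduces
the Cauchy data that we are able to realize, and Section \ref{sec4} contains the
exact realization theorem. In Section \ref{sec5} we build the network and prove
the main theorems. The approximation result used in Section \ref{sec4} is proved
in the Appendix (Section \ref{sec6}).

\section{Main results}\label{sec2}

\subsection{Notation and main assumptions}
By an \emph{admittivity} we mean a bounded measurable complex $n\times n$ matrix
$\gamma$ such that $\Re(\gamma\xi\cdot\overline\xi)\geq c|\xi|^2$ for some $c>0$
and all $\xi\in\CC^n$. Solutions are understood in the weak sense. Cubes are closed
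and have sides parallel to the axes, $Q_0=[0,1]^n$, and $\nu$ is the outer unit
normal. Integrals on boundaries are taken with respect to surface measure.

\medskip
\noindent{\bf (H1)} {\it Assumptions on $\om$.} We have $n\geq3$, and
$\om\subset\RR^n$ is a bounded domain whose boundary is Lipschitz and connected.

\medskip
\noindent{\bf (H2)} {\it Assumptions on the hidden region.} $K$ is a compact
subset of $\om$.

\subsection{The main theorems}
Our first result gives the shield.

\begin{theo}\label{teo1}
Let $\om$ and $K$ satisfy {\bf (H1)} and {\bf (H2)}. There exists $k_0>1$ with the
following property. For every $k\in(0,1/k_0]\cup[k_0,\infty)$ there is a
measurable set $D$, with $\overline D\subset\om\setminus K$, such that every
solution $u\in H^1_{\rm loc}(\om)$ of
\[
\dv(\gamma_D\nabla u)=0\quad\text{in }\om
\]
is constant in a neighbourhood of $K$. The same holds with $\gamma_D$ replaced by
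any admittivity which coincides with $\gamma_D$ in $\om\setminus K$.
\end{theo}

The consequences for the inverse problem are as follows.

\begin{theo}\label{teo2}
Let $\om$ satisfy {\bf (H1)}.
\begin{enumerate}
\item[(a)] Let $K$, $k$ and $D$ be as in Theorem \ref{teo1}. For every current
$h$, all the admittivities which coincide with $\gamma_D$ in $\om\setminus K$ give
the same solution of \eqref{neumann}. In particular
\[
\Lambda_{D\cup D'}=\Lambda_D\qquad\text{for every measurable }D'\subset K.
\]
\item[(b)] For every $\eta>0$ there exists $k_0>1$ such that, for every
$k\in(0,1/k_0]\cup[k_0,\infty)$, there are measurable sets $D_1\subset D_2$,
compactly contained in $\om$, with
\[
|D_1|<\eta,\qquad |D_2|>|\om|-\eta,\qquad \Lambda_{D_1}=\Lambda_{D_2}.
\]
\end{enumerate}
\end{theo}

By nesting shields we get a Liouville theorem with no growth condition.

\begin{theo}\label{teo3}
Let $n\geq3$. There exists $k_*>1$, depending only on $n$, such that for every
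$k\geq k_*$ there is a measurable $\gamma:\RR^n\to\{1,k\}$ for which every
solution $u\in H^1_{\rm loc}(\RR^n)$ of $\dv(\gamma\nabla u)=0$ is constant.
\end{theo}

\begin{rem}
Regard $\gamma_D$ as a known background. By Theorem \ref{teo2}(a), every inclusion
in $K$, of any admittivity, has $\delta W=0$ for every current. Hence no upper size
estimate holds for bounded measurable backgrounds. Part (b) does not contradict
\eqref{size}, whose constants depend on $k$. The shield itself is visible, that is
$\Lambda_D\neq\Lambda_\emptyset$ when $|D|>0$. By placing a shield in a ball
contained in $\om$, one sees that $\Lambda_D$ fails to determine $|D|$ as soon as
$\max\{k,1/k\}$ exceeds a constant depending only on $n$. The condition $n\geq3$ is
necessary by \cite{AP}. We make no claim for $k$ close to $1$.
\end{rem}

\section{Passive Cauchy data}\label{sec3}

In Sections \ref{sec3}, \ref{sec4} and \ref{sec6} an integer $N\geq1$ is fixed, and
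$N$ real potentials are arranged in a column vector $U$. From now on $p=2n$, so that
on a cube $W^{2,p}\subset C^{1,1/2}$. The norms of vector valued maps are built from
Euclidean norms.

\subsection{Balance conditions}
Let $Q$ be a cube. For bounded $U,g:\der Q\to\RR^N$ we define the \emph{defect}
\[
\df(U,g)=\Big(\int_{\der Q}g,\ \int_{\der Q}(gU^T-Ug^T)\Big).
\]
It is a pair $(b,\omega)$ consisting of a vector and a skew-symmetric matrix. For
$U\in C^1(Q;\RR^N)$ we put $\df_Q(U)=\df(U,\der_\nu U)$, and we say that $U$ is
\emph{balanced} on $Q$ if $\df_Q(U)=0$. This expresses conservation of current and
reciprocity. If $Q$ is divided into finitely many cubes, $\df_Q(U)$ is the sum of
the defects of $U$ on the pieces.

By a \emph{kernel} we mean a real symmetric measurable function $\kappa$ on
$\der Q\times\der Q$ such that $\sup_x\int|\kappa(x,y)||x-y|\,dy<\infty$. We set
\[
\MM_\kappa U(x)=\int_{\der Q}\kappa(x,y)\big(U(x)-U(y)\big)\,dy .
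\]
When $\kappa\geq0$, this is the current drawn by a network which joins $x$ to $y$
with conductance $\kappa(x,y)$. We have
$\|\MM_\kappa U\|_\infty\leq C_\kappa\|U\|_{C^1(Q)}$ and, for $u,v\in C^1(Q)$,
\begin{equation}\label{sym}
\int_{\der Q}v\,\MM_\kappa u=\frac12\iint\kappa(x,y)(u(x)-u(y))(v(x)-v(y))\,dx\,dy .
\end{equation}
In particular $\df(U,\MM_\kappa U)=0$.

\begin{definition}
Let $U\in C^1(Q;\RR^N)$.

(i) $U$ is \emph{passive} if $1,U_1,\dots,U_N$ are linearly independent on
$\der Q$ and $\der_\nu U=\MM_\kappa U$ a.e.\ on $\der Q$ for some kernel with
$\inf\kappa>0$.

(ii) Let $k>1$. $U$ is \emph{$k$-realizable} if there are a measurable
$\gamma:Q\to\{k^{-1/2},k^{1/2}\}$ and $\widetilde U\in H^1(Q;\RR^N)$ such that
$\widetilde U=U$ on $\der Q$ and
\[
\int_Q\gamma\nabla\widetilde U_j\cdot\nabla v=\int_{\der Q}v\,\der_\nu U_j
\qquad\text{for all }v\in H^1(Q),\ j=1,\dots,N.
\]
\end{definition}

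Either property depends only on the Cauchy data of $U$ and implies that $U$ is
balanced. All three properties are preserved by similarities between cubes and by
invertible affine maps of $\RR^N$. The constants in the next lemma are given by
explicit formulas, which we shall use.

\begin{lem}\label{algebra}
Let $U:\der Q\to\RR^N$ be continuous.
\begin{enumerate}
\item[(a)] Let $\beta:\der Q\to\RR$ and $\phi:\der Q\to\RR^N$ be bounded, with
$\int\beta=1$, $\int\phi=0$ and $X=\int\phi U^T$ invertible. Put $m=\int\beta U$.
For every vector $b$ and skew-symmetric matrix $\omega$, the function
\begin{equation}\label{flux}
g=b\beta+\tfrac12(\omega-bm^T+mb^T)X^{-1}\phi
\end{equation}
satisfies $\df(U,g)=(b,\omega)$.
\item[(b)] Let $\Gamma\subset\der Q$ have positive measure, let $U_\Gamma$ be the
mean of $U$ on $\Gamma$, and assume that the covariance matrix
$A=\int_\Gamma(U-U_\Gamma)(U-U_\Gamma)^T$ is invertible. If $e$ is bounded,
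vanishes outside $\Gamma$ and satisfies $\df(U,e)=0$, then $e=\MM_{\kappa'}U$ for
a kernel $\kappa'$ which vanishes outside $\Gamma\times\Gamma$ and satisfies
$|\kappa'|\leq C\|e\|_\infty$. Here $C$ depends only on upper bounds for $N$,
$|\der Q|$, $\|U\|_\infty$ and $|A^{-1}|$.
\end{enumerate}
\end{lem}

\begin{proof}
In (a) we have $\int g=b$ and $\int gU^T=\frac12(\omega+bm^T+mb^T)$, which gives
the claim. In (b) let $V=\chi_\Gamma A^{-1}(U-U_\Gamma)$, so that $\int V=0$ and
$\int UV^T=I$. The matrix $\Sigma=\int eU^T$ is symmetric. Put
\[
\kappa'(x,y)=V(x)\cdot\Sigma V(y)-e(x)\cdot V(y)-V(x)\cdot e(y).
\]
Then $\int\kappa'(x,y)\,dy=0$ and
$\int\kappa'(x,y)U(y)\,dy=\Sigma V(x)-e(x)-\Sigma^TV(x)=-e(x)$.
\end{proof}

\begin{lem}\label{open}
Let $\FF$ be a compact subset of $C^1(Q;\RR^N)$ consisting of passive maps. Every
balanced map which is close enough to $\FF$ in $C^1(Q)$ is passive.
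\end{lem}

\begin{proof}
By compactness it suffices to consider one passive map $U$, with kernel $\kappa$.
If $U'$ is balanced and close to $U$, then $e=\der_\nu U'-\MM_\kappa U'$ is
uniformly small and $\df(U',e)=0$. Lemma \ref{algebra}(b), with $\Gamma=\der Q$,
gives $e=\MM_{\kappa'}U'$ with $|\kappa'|\leq\frac12\inf\kappa$. So $U'$ is passive
with kernel $\kappa+\kappa'$.
\end{proof}

\subsection{The affine case}
Let $F_0=\{y\in Q_0:y_1=1\}$, and let
\[
Y=\big\{y\in\RR^n:\ |y_1-1|<\tfrac14,\ |y_i-\tfrac12|<\tfrac14\text{ for }i\geq2\big\},
\qquad F_0'=F_0\cap\overline Y .
\]

\begin{lem}\label{affine}
There is a kernel $\kappa_0$ on $\der Q_0$, with $\inf\kappa_0>0$, such that
\begin{equation}\label{k0}
\int_{\der Q_0}\kappa_0(x,y)(x-y)\,dy=\nu(x)\quad\text{a.e.}
\end{equation}
For each face $F$ of $Q_0$, $\kappa_0$ agrees a.e.\ on $F\times F_0'$ with a
continuous function on this compact set.
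\end{lem}

\begin{proof}
Let $O$ be the ball of radius $1/4$ concentric with $Q_0$. For $x\in\der Q_0$ and a
unit vector $\theta$, let $l(x,\theta)\leq1/2$ be the length of the intersection of
$O$ with the line $x+\RR\theta$. Put $c_n=2n/|\mathbb S^{n-1}|$, so that
$c_n\int_{\theta\cdot\nu>0}(\theta\cdot\nu)\theta\,d\theta=\nu$. With
$\theta=(x-y)/|x-y|$ define
\[
\kappa_1(x,y)=c_n\big(1-l(x,\theta)\big)
\frac{|\theta\cdot\nu(x)||\theta\cdot\nu(y)|}{|x-y|^n}.
\]
Since $d\theta=|\theta\cdot\nu(y)||x-y|^{1-n}dy$, this is a nonnegative kernel and
\[
\int\kappa_1(x,y)(x-y)\,dy=c_n\int_{\theta\cdot\nu(x)>0}
(1-l(x,\theta))(\theta\cdot\nu(x))\,\theta\,d\theta .
\]
For $z\in O$ consider the mean value weights (compare \cite{F})
\[
\mu_z(x)=\frac{(x-z)\cdot\nu(x)}{|x-z|^{n+1}},\qquad m_z=\int_{\der Q_0}\mu_z .
\]
They lie between two positive constants, and
$\int\mu_z(y)(y-z)\,dy=\int_{\mathbb S^{n-1}}\theta\,d\theta=0$. Hence the kernel
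$\kappa_2(x,y)=c_n\int_Om_z^{-1}\mu_z(x)\mu_z(y)\,dz$ has a positive infimum and,
in polar coordinates about $x$,
\[
\int\kappa_2(x,y)(x-y)\,dy=c_n\int_O\mu_z(x)(x-z)\,dz
=c_n\int_{\theta\cdot\nu(x)>0}l(x,\theta)(\theta\cdot\nu(x))\,\theta\,d\theta .
\]
So $\kappa_0=\kappa_1+\kappa_2$ satisfies \eqref{k0}. The last assertion holds
because $\kappa_1=0$ on $F_0\times F_0$, while the other faces are at distance at
least $1/4$ from $F_0'$.
\end{proof}

\subsection{A model class}
We now add $N$ tags to the $n$ affine potentials.

\begin{lem}\label{model}
There exist $\tau\in C_c^\infty(Y;\RR^N)$ and $\ep_0,c>0$ with the following
properties.
\begin{enumerate}
\item[(a)] On $F_0$ we have $\der_1\tau=\rho\tau$, with $\rho$ a smooth scalar
function. The matrix $\int_{F_0}\tau\tau^T$ is invertible, and
$\int_{F_0}\ell\tau=\int_{F_0}\ell\rho\tau=0$ for every affine function $\ell$.
\item[(b)] Let $\EE$ be the set of all balanced maps on $Q_0$ of the form
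\begin{equation}\label{classE}
U(y)=B\binom{y}{\tau(y)}+E(y),\qquad BB^T=I,\quad
\|E\|_{W^{2,p}(Q_0)}\leq\ep_0,
\end{equation}
where $B$ is a real $N\times(n+N)$ matrix. Every $U\in\EE$ is passive and
\begin{equation}\label{coercive}
\int_{\der Q_0}(\xi\cdot U)\,\der_\nu(\xi\cdot U)\geq c|\xi|^2
\qquad\text{for all }\xi\in\RR^N.
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
Fix $\chi\in C_c^\infty(F_0\cap Y)$ with $0\leq\chi\leq1$ and $\chi\not\equiv0$. Fix
also $\zeta\in C_c^\infty(-\frac14,\frac14)$ equal to $1$ near $0$. The function
$\rho_0(y)=\int\kappa_0(x,y)\,dx$ is continuous on $F_0'$. Let $\rho$ be a smooth
uniform approximation of it. For a large $\lambda$ and $j=1,\dots,N$ let
\[
\phi_j=\chi\,\big(\cos(j\lambda y_2)-r_j\big),
\]
where $r_j$ is the orthogonal projection, in $L^2(F_0,\chi\,dy)$, of
$\cos(j\lambda y_2)$ onto the finite dimensional space spanned by $\ell$ and
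$\ell\rho$ with $\ell$ affine. Writing $y=(y_1,y')$, put
\[
\tau(y)=\phi(y')\big(1+(y_1-1)\rho(y')\big)\zeta(y_1-1).
\]
As $\lambda\to\infty$ we have $\chi r_j\to0$ uniformly, $\phi\rightharpoonup0$ in
$L^2$, and $\int\phi\phi^T\to\frac12(\int\chi^2)I$. This gives (a). Extend $\phi$
by zero to $\der Q_0$. Then
\[
\der_\nu\tau(x)-\MM_{\kappa_0}\tau(x)=(\rho-\rho_0)(x)\phi(x)
+\int_{F_0'}\kappa_0(x,y)\phi(y)\,dy .
\]
By the continuity in Lemma \ref{affine}, the integral tends to zero uniformly in
$x$. Thus, given $\eta>0$, we can choose first $\rho$ and then $\lambda$ so that
$\Theta=\binom y\tau$ satisfies
$\|\der_\nu\Theta-\MM_{\kappa_0}\Theta\|_\infty\leq\eta$. On $\der Q_0$ the map
$\Theta$ is bounded and its covariance matrix, which is block diagonal, is bounded
from below. Both bounds are independent of $\eta$.

For small $\ep_0$, every $U$ as in \eqref{classE} obeys the same two bounds up to a
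factor $2$, and $e=\der_\nu U-\MM_{\kappa_0}U$ satisfies
$\|e\|_\infty\leq\eta+C\ep_0$. If $U$ is balanced, Lemma \ref{algebra}(b) gives
$\der_\nu U=\MM_{\kappa_0+\kappa'}U$ with $|\kappa'|\leq C(\eta+\ep_0)$, where $C$
does not depend on $\eta$ or $\ep_0$. We fix them so small that
$|\kappa'|\leq\frac12\inf\kappa_0$. Then $U$ is passive, and \eqref{coercive}
follows from \eqref{sym}.
\end{proof}

The set $\EE$ is bounded in $W^{2,p}$ and compact in $C^1$. We say that a map on a
cube is \emph{of class $\EE$} if it is obtained from an element of $\EE$ by a
similarity and an invertible affine map of $\RR^N$.

\begin{rem}\label{normalize}
Suppose that $U=A+a\tau+R$ is balanced on $Q_0$, where $A$ is an \emph{arbitrary}
affine map, $a>0$ and $\|R\|_{W^{2,p}}\leq\ep_0a$. Then $U$ is of class $\EE$.
Indeed, let $L$ be the linear part of $A$, let $B_0=(L,aI)$ and
$T=(B_0B_0^T)^{-1/2}$. The operator norm of $T$ is at most $1/a$, so $T(U-A(0))$
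has the form \eqref{classE} with $B=TB_0$ and $E=TR$.
\end{rem}

\section{Main tools: realization of Cauchy data by two phases}\label{sec4}

The aim of this section is the following result.

\begin{theo}[Exact Realization]\label{exact}
Let $n\geq3$ and let $U\in W^{2,p}(Q;\RR^N)$ be passive on a cube $Q$. Then $U$ is
$k$-realizable for every sufficiently large $k$.
\end{theo}

We shall deduce it from its approximate version, which is proved in the Appendix.

\begin{prop}[Approximate Realization]\label{approx}
Let $n\geq3$, let $U\in W^{2,p}(P;\RR^N)$ be passive on a cube $P$, and let
$\delta>0$. For every sufficiently large $k$ there is $E\in W^{2,p}(\RR^n;\RR^N)$
such that $\|E\|_{W^{2,p}}\leq\delta$ and $U+E$ is $k$-realizable on $P$.
\end{prop}

Let $1/d\geq3$ be an integer and divide $Q_0$ into cubes of side $d$. We call
$P=[d,1-d]^n$ the \emph{core}. The cubes of the grid which are not contained in $P$
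are the \emph{layer cubes}.

\begin{lem}[Subdivision]\label{step}
Let $\FF$ be a set of passive maps on $Q_0$ which is bounded in $W^{2,p}$ and
compact in $C^1$. There exist $d$ and $k_0$ such that, for every $k\geq k_0$ and
every $U\in\FF$, there is $U'\in W^{2,p}(Q_0;\RR^N)$ with the following properties:
\begin{enumerate}
\item[(i)] $U'=U$ near $\der Q_0$;
\item[(ii)] $U'$ is $k$-realizable on the core;
\item[(iii)] $U'$ is of class $\EE$ on every layer cube.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $t\in(0,1)$ with $2nt\|\tau\|_{W^{2,p}(\RR^n)}\leq\ep_0/4$. Constants $C$ may
depend on $\FF$, $\tau$ and $t$, but not on $d$ or on $U\in\FF$. For a grid cube
$q$, let $\|f\|_q$ be the $W^{2,p}(Q_0)$ norm of $f$ composed with a similarity of
$Q_0$ onto $q$. If $A_q$ is the first order Taylor polynomial of $U$ at the centre
of $q$, then
\begin{equation}\label{taylor}
\|U-A_q\|_q\leq Cd^{2-n/p}\|D^2U\|_{L^p(q)}\leq Cd^{3/2}.
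\end{equation}

\emph{Step 1: the tags.}
For a layer cube $q$, let $j(q)\in\{1,\dots,n\}$ be the number of faces of $Q_0$
that it meets. If $j(q)=1$, the \emph{parent} of $q$ is the core. Otherwise we
choose as its parent a layer cube $q'$ which shares a face with $q$ and has
$j(q')=j(q)-1$. Let $F(q)$ be the face of $q$ which lies on its parent, and put
\[
a_{F(q)}=a_q=t^{j(q)}d^{7/6}.
\]
For every other face $F$ common to two layer cubes put $a_F=t^{n+1}d^{7/6}$. We call
all these faces \emph{tagged}. For a tagged face $F$, let $\tau_F$ and $Y_F$ be
$\tau$ and $Y$ transported by a similarity which takes $F_0$ to $F$ and $Q_0$ to an
adjacent grid cube. If $F=F(q)$, we take this cube to be $q$. The boxes $Y_F$ are
disjoint, and $\overline{Y_F}$ meets no face of the grid other than $F$. Define
\[
U^*=U+\sum_Fa_F\tau_F .
\]
Then $\|U^*-U\|_{C^1(Q_0)}\leq Cd^{1/6}$.

\emph{Step 2: moving a defect across a face.}
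Let $F$ be a tagged face of a layer cube $q$. By \eqref{taylor} and Lemma
\ref{model}(a),
\[
X_F:=\int_F\tau_F(U^*)^T=d^{n-1}\Big(a_F\int_{F_0}\tau\tau^T+O(d^{3/2})\Big).
\]
Hence $|X_F^{-1}|\leq Cd^{1-n-7/6}$ for small $d$. We say that a defect has
\emph{size} at most $s$ at $q$ if, once the value of $U^*$ at the centre of $q$ is
taken as the origin of $\RR^N$, its components satisfy $|b|\leq sd^{n-1}$ and
$|\omega|\leq sd^n$. Passing from $q$ to a neighbouring cube moves the origin by
$O(d)$, and so multiplies the size at most by $C$.

Given such a defect, define $g$ on $F$ by \eqref{flux}, with $\phi=\tau_F|_F$ and
with $\beta$ a rescaled copy of a fixed smooth bump supported in $F_0\cap Y$. Here
$|m|\leq Cd$. So $g$, and its derivatives up to order two in the rescaled variables,
are bounded by $Csd^{-1/6}$. Let $x_\perp$ be the signed distance from $F$, positive
outside $q$, and put $\psi=-x_\perp\zeta(x_\perp/d)g$, with $\zeta$ as in the proof
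of Lemma \ref{model}. Then $\psi\in C_c^\infty(Y_F)$, $\psi=0$ on $F$, and
\begin{equation}\label{psi}
\|\psi\|_{q'}\leq Csd^{5/6}\qquad\text{for both grid cubes $q'$ adjacent to }F.
\end{equation}
Adding $\psi$ changes no trace on any face of the grid. It subtracts $(b,\omega)$
from the defect of $q$ and adds it to the defect of the cube on the other side of
$F$.

\emph{Step 3: balancing the layer.}
On a layer cube $q$ the map $A_q+\sum_Fa_F\tau_F$ is balanced. Indeed, affine
functions are harmonic, and by Lemma \ref{model}(a) each tag has zero total flux and
gives no contribution when paired with an affine function or with a tag. By
\eqref{taylor}, the defect of $U^*$ on $q$ therefore has size at most $Cd^{1/2}$.

We treat the layer cubes in decreasing order of $j(q)$, and move the current defect
of each of them to its parent by Step 2. The number of descendants of a layer cube
is bounded in terms of $n$, so all the defects moved have size at most $Cd^{1/2}$.
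We obtain a map $U^\sharp$, equal to $U$ near $\der Q_0$ and balanced on every layer
cube. By additivity it is balanced on the core as well.

Every tagged face $F\neq F(q)$ of $q$ has $a_F\leq ta_q$. So \eqref{taylor},
\eqref{psi} and the choice of $t$ give
\begin{equation}\label{sharp}
\|U^\sharp-A_q-a_q\tau_{F(q)}\|_q\leq\frac{\ep_0}4a_q+Cd^{4/3}.
\end{equation}
Moreover $\|U^\sharp-U\|_{C^1(Q_0)}\leq Cd^{1/6}$. Since $\FF$ is bounded in
$C^{1,1/2}$, the restriction of $U^\sharp$ to $P$, dilated to $Q_0$, is within
$Cd^{1/6}$ of $U$ in $C^1$. By Lemma \ref{open}, $U^\sharp$ is passive on $P$ for
small $d$.

Let $C_\FF$ be the diameter of $\FF$ in $W^{2,p}$. We now fix $d$ so small that all
the above holds and that, with the constant of \eqref{sharp},
\begin{equation}\label{choiced}
Cd^{4/3}+C_\FF d^{3/2}\leq\frac{\ep_0}4\,t^nd^{7/6}.
\end{equation}
We also take $d$ so small that the bound for $X_F^{-1}$ in Step 2 persists when a
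map $f$ with $\|f\|_q\leq(C_\FF+1)d^{3/2}$ is added to $U^*$. From now on constants
$C_d$ may depend on $d$.

\emph{Step 4: reduction to finitely many cores.}
Let $\delta>0$, and let $U^1,\dots,U^J\in\FF$ be a $\delta$-net of $\FF$ in $C^1$.
We apply Proposition \ref{approx} to the $J$ maps $(U^i)^\sharp$ on $P$. It gives
$k_0$ and, for $k\geq k_0$, maps $E^i$ with $\|E^i\|_{W^{2,p}}\leq\delta$ such that
$(U^i)^\sharp+E^i$ is $k$-realizable on $P$.

Fix a smooth $\chi$ with $0\leq\chi\leq1$, equal to $0$ near $P$ and to $1$ near
$\der Q_0$. Given $U\in\FF$, choose $i$ with $\|U-U^i\|_{C^1}\leq\delta$ and put
\[
U''=(U^i)^\sharp+f,\qquad f=(1-\chi)E^i+\chi(U-U^i).
\]
This map satisfies (i) and (ii), and
\begin{equation}\label{f}
\|f\|_{C^1(Q_0)}\leq C_d\delta,\qquad \|f\|_q\leq C_\FF d^{3/2}+C_d\delta .
\end{equation}
So the defects of $U''$ on the layer cubes are bounded by $C_d\delta$. Their sum is
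zero, because $U''$ is balanced on $Q_0$ and on $P$.

The layer cubes form a connected graph under adjacency through faces, and all the
faces involved are tagged. We choose a spanning tree and use Step 2, with $U''$ in
place of $U^*$, to move all the defects to its root, where they cancel. The
corrections have norms at most $C_d\delta$ and vanish near $P$ and near $\der Q_0$.
The resulting map $U'$ satisfies (i) and (ii) and is balanced on every layer cube.
By \eqref{sharp}--\eqref{f}, with $A_q$ the Taylor polynomial of $U^i$,
\[
\|U'-A_q-a_q\tau_{F(q)}\|_q\leq\frac{\ep_0}2a_q+C_d\delta\leq\ep_0a_q
\]
if $\delta$ is small. Remark \ref{normalize} gives (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{exact}]
We may assume that $Q=Q_0$. Take $d$ and $k_0$ from Lemma \ref{step} for
$\FF=\EE\cup\{U\}$, and let $k\geq k_0$. We apply the lemma to $U$, then on each
layer cube, and so on. This is possible, with the same $d$ and $k$, by (iii).

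After $m$ steps $Q_0$ is divided into finitely many cores and finitely many
remaining cubes. The total volume of the latter is $(1-(1-2d)^n)^m$. Each core
carries a conductivity $\gamma$ with values $k^{\pm1/2}$ and a vector of solutions,
and these are never changed again. Each remaining cube carries a map of class $\EE$.
The cores of all generations cover almost all of $Q_0$, so $\gamma$ is defined a.e.

Fix a component $u$ of $U$, and let $u_m$ be the corresponding component of the map
on $Q_0$ obtained after $m$ steps. Define $J_m=\gamma\nabla u_m$ on the cores. On a
remaining cube $q$, let $J_m$ be the gradient of a harmonic function with Neumann
data $\der_\nu(u_m|_q)$. Each step preserves the Cauchy data of the cube being
divided, and $U'$ is $C^1$ across the new faces. By induction, $u_m\in H^1(Q_0)$,
$u_m=u$ on $\der Q_0$, and
\begin{equation}\label{Jm}
\int_{Q_0}J_m\cdot\nabla v=\int_{\der Q_0}v\,\der_\nu u
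\qquad\text{for all }v\in H^1(Q_0).
\end{equation}
On a remaining cube $q$, after rescaling, $u_m$ has the form
$\xi\cdot V+\text{const}$ with $V\in\EE$. By \eqref{coercive}, the boundedness of
$\EE$ in $C^1$ and scaling,
\[
\int_q\big(|\nabla u_m|^2+|J_m|^2\big)\leq C\int_{\der q}u_m\,\der_\nu(u_m|_q)
=C\int_qJ_m\cdot\nabla u_m .
\]
The inequality between the first and the last term also holds on the cores, with
$C$ depending on $k$. Summing, and taking $v=u_m$ in \eqref{Jm}, we get
\[
\int_{Q_0}\big(|\nabla u_m|^2+|J_m|^2\big)\leq C\int_{\der Q_0}u\,\der_\nu u
\]
with $C$ independent of $m$. Along a subsequence, $u_m\rightharpoonup\widetilde u$
in $H^1$ and $J_m\rightharpoonup J$ in $L^2$. On each core both sequences are
eventually constant, so $J=\gamma\nabla\widetilde u$ a.e.\ in $Q_0$. The boundary
condition and \eqref{Jm} pass to the limit. As $\gamma$ is the same for all the
components, $U$ is $k$-realizable.
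\end{proof}

\section{Proof of the main results}\label{sec5}

Let $\om$ and $K$ satisfy {\bf (H1)} and {\bf (H2)}. We first describe an infinite
resistor network. We then encode its harmonic functions as passive Cauchy data on
cubes, and finally we show that the realizations of these data exhaust all
solutions. In this section constants may depend on $\om$ and $K$.

\medskip
\noindent\emph{The network.}
Identify a collar of $\der\om$ in $\om\setminus K$ with $\der\om\times(0,1)$, and let
$G$ be the domain obtained by removing $\der\om\times(0,\frac12]$ from $\om$. Then
$K\subset G$ and $\overline G\subset\om$. Let $\WW$ be the Whitney decomposition of
$G$ into dyadic cubes \cite[Chapter VI]{S}. The side $\ell_Q$ of $Q\in\WW$ is
comparable to $\operatorname{dist}(Q,\der G)$, and the sides of two cubes which
touch differ at most by a factor $4$.

Choose $s>\frac12$ so close to $\frac12$ that the connected open set
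$\der\om\times(\frac12,s)$ is disjoint from all the cubes which meet $K$. Let $\VV$
be the set of cubes which meet $\der\om\times(\frac12,s)$. The other cubes are
finite in number, and their union $H$ is a neighbourhood of $K$. We join
$a,b\in\VV$ by an edge if their intersection is $(n-1)$-dimensional, and give this
edge the conductance
\[
w_{ab}=\min\{\ell_a,\ell_b\}^{n-2}.
\]
The graph $\VV$ is infinite and has bounded degree. It is connected, as one sees by
following paths in general position in $\der\om\times(\frac12,s)$. A function
$c:\VV\to\RR$ is \emph{harmonic} at $a$ if $\sum_bw_{ab}(c_b-c_a)=0$.

Fix a smooth even $\vartheta:\RR\to[0,1]$, equal to $1$ on
$[0,\frac12+\frac1{64}]$ and to $0$ on $[\frac12+\frac1{32},\infty)$. For $Q\in\WW$
with centre $x_Q$ let
\[
\vartheta_Q(x)=\prod_{i=1}^n\vartheta\Big(\frac{x_i-x_{Q,i}}{\ell_Q}\Big),\qquad
\psi_Q=\frac{\vartheta_Q}{\sum_{Q'\in\WW}\vartheta_{Q'}} .
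\]
The support of $\vartheta_Q$ meets only cubes which touch $Q$. Their faces lie in
hyperplanes $x_i\in\frac14\ell_Q\mathbb Z$, on which $\der_i\vartheta_Q=0$. Hence
every $\psi_Q$ has zero normal derivative on the boundary of every cube of $\WW$.

Fix $a_0\in\VV$. Put $\pi(Q)=a_0$ if $Q\cap H\neq\emptyset$, and $\pi(Q)=Q$
otherwise. For $c:\VV\to\RR$ define
\[
\II c=\sum_{Q\in\WW}c_{\pi(Q)}\psi_Q .
\]
This function is smooth in $G$ and constant on $H$. Fix an integer $r\geq2$ such
that, whenever $Q\in\VV$ meets $Q'\in\WW$, the graph distance from $Q$ to $\pi(Q')$
is at most $r$. Such an $r$ exists: apart from finitely many pairs, $\pi(Q')=Q'$ and
$Q$ is joined to $Q'$ through the at most $2^n$ cubes which contain a common point.
Let $B_Q\subset\VV$ be the closed graph ball of radius $r$ about $Q$, and let
$B_Q^+$ be that of radius $r+1$.

\medskip
\noindent\emph{The wires.}
Let $M=\max_Q\#B_Q$. To each $Q\in\VV$ we assign the set $B_Q$ and $M-\#B_Q$ copies
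of the set $\{Q\}$. We call these sets \emph{clusters}, and we call $Q$ their
\emph{host}. Clusters are counted with multiplicity. Since $a\in B_Q$ if and only if
$Q\in B_a$, each vertex belongs to exactly $M$ clusters.

Give each edge an orientation $(a,b)$. There are as many clusters containing $a$ but
not $b$ as clusters containing $b$ but not $a$, and we match the former bijectively
with the latter. To a matched pair $(S,S')$ we attach a \emph{wire}, that is, the
following walk $Q^0,\dots,Q^m$ in $\VV$. It goes along a geodesic from the host of
$S$ to $a$, then to $b$, back to $a$ and again to $b$, and finally along a geodesic
to the host of $S'$. Thus $3\leq m\leq2r+3$. For $0<i<m$ the vertex $Q^i$ is within
distance $r-1$ of $a$ or of $b$, so that
\begin{equation}\label{inner}
a,b\in B_{Q^i}\qquad\text{for }0<i<m.
\end{equation}
Each cluster $S$ is an end of exactly one wire for each edge which leaves $S$.

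The number of times that wires cross a given common face is uniformly bounded. To
each crossing we assign a small open box centred on that face. We take these boxes
disjoint, contained in the union of the two cubes, and away from the rest of their
boundaries. Their positions relative to the face are chosen from a fixed finite
list.

In the box of the $i$-th crossing of a wire, write $x=(x',x_\perp)$, where $x_\perp$
is the signed distance from the face, positive in $Q^i$. Let $\beta_i(x')$ and
$\chi_i(x)$ be rescaled copies of two fixed smooth bumps with values in $[0,1]$. We
require that $\chi_i$ be compactly supported in the box, even in $x_\perp$, and
equal to $1$ on the \emph{plate} $\{x_\perp=0,\ \beta_i>0\}$. Put
$\widehat\beta_i=\beta_i/\int\beta_i\,dx'$, $\sigma=1/(m+1)$, and
\[
s_1=\sigma\beta_1,\qquad s_i=i\sigma\quad(1<i<m),\qquad s_m=1-\sigma\beta_m .
\]
Note that $\inf s_{i+1}-\sup s_i\geq\sigma$. For $c:\VV\to\RR$ we define $u_c=\II c$
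outside the boxes and, in the box just described,
\begin{equation}\label{uc}
u_c=(1-\chi_i)\,\II c+\chi_i\Big(c_a+\big(s_i+w_{ab}\widehat\beta_i\,x_\perp\big)(c_b-c_a)\Big).
\end{equation}
The function $u_c$ is smooth in $G$, constant on $H$ and linear in $c$, and $u_c=1$
when $c=1$. Its normal derivative on the boundaries of the cubes vanishes except on
the plates, where
\begin{equation}\label{plateflux}
\der_\perp u_c=w_{ab}\widehat\beta_i\,(c_b-c_a).
\end{equation}
The restriction of $u_c$ to $Q\in\VV$ depends only on the values of $c$ on $B_Q^+$.

Let $\mathcal H_Q$ be the space of functions on $B_Q^+$ which are harmonic at every
vertex of $B_Q$. Choose a basis $1,c^1,\dots,c^N$ of $\mathcal H_Q$, where $N$
depends on $Q$, and put
\[
U_Q=(u_{c^1},\dots,u_{c^N})^T\ \text{ on }Q,\qquad
z_a=(c^1_a,\dots,c^N_a)^T\ \text{ for }a\in B_Q^+ .
\]
(If $N=0$ there is nothing to realize on $Q$.) The construction on $Q$ is determined
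by the position of the nearby cubes relative to $Q$, by the map $\pi$ on the cubes
which meet $Q$, and by the list of the plates on $\der Q$ with their edges and their
indices $i,m$. There are finitely many possibilities for these data, and \eqref{uc}
is invariant under scaling. Choosing the bases accordingly, we see that \emph{up to
similarities there are only finitely many maps $U_Q$}.

\begin{prop}\label{passive}
For every $Q\in\VV$ the map $U=U_Q$ is passive.
\end{prop}

\begin{proof}
Let $\Pi\subset\der Q$ be the union of the plates at which wires end at the cluster
$B_Q$. There is one such plate for each edge $\{a,b\}$ with $a\in B_Q$ and
$b\notin B_Q$. On it, whatever the orientation of the edge,
\begin{equation}\label{endplate}
U=z_a+\sigma\beta\,(z_b-z_a),\qquad
\der_\nu U=w_{ab}\widehat\beta\,(z_b-z_a)=\mu\,(U-z_a),
\end{equation}
where $\beta$ is the bump of the plate and $\mu=w_{ab}/(\sigma\int\beta)$ is a
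positive constant.

\emph{Step 1: a nonnegative kernel.}
For $x\in\Pi$, let $a(x)$ and $\mu(x)$ be the vertex $a$ and the constant $\mu$ in
\eqref{endplate}. Harmonicity at $a\in B_Q$ can be written as
\begin{equation}\label{kirchhoff}
\sum_{b\in B_Q}w_{ab}(z_a-z_b)+\int_{\{a(y)=a\}}\mu(y)\big(z_a-U(y)\big)\,dy=0 .
\end{equation}
The matrix $T$ of this linear system for $(z_a)_{a\in B_Q}$ is the Laplacian of the
connected graph $B_Q$ plus a nonzero nonnegative diagonal matrix. Hence $T^{-1}$ is
symmetric and has positive entries. We get
$z_a=\int_\Pi(T^{-1})_{a,a(y)}\mu(y)U(y)\,dy$. Since constants also satisfy
\eqref{kirchhoff}, we have $\int_\Pi(T^{-1})_{a,a(y)}\mu(y)\,dy=1$. Therefore, for
$x\in\Pi$,
\[
\der_\nu U(x)=\int_\Pi\mu(x)(T^{-1})_{a(x),a(y)}\mu(y)\big(U(x)-U(y)\big)\,dy .
\]
The same computation applies to the end plates of each cluster $\{Q\}$.

The other plates on $\der Q$ come in pairs, namely the $i$-th and the $(i+1)$-th
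plate of a wire with $Q^i=Q$ and $0<i<m$. By \eqref{uc} and \eqref{plateflux}, the
normal derivative of $U$ on both of them is produced by the symmetric kernel which
equals
\[
\frac{w_{ab}\,\widehat\beta_i(x)\,\widehat\beta_{i+1}(y)}{s_{i+1}(y)-s_i(x)}
\]
for $x$ in the first plate and $y$ in the second. Adding all these kernels we get a
bounded kernel $\kappa_1\geq0$ such that $\der_\nu U=\MM_{\kappa_1}U$ on $\der Q$
and $\inf_{\Pi\times\Pi}\kappa_1>0$.

\emph{Step 2: a maximum principle.}
We claim that if $c\in\mathcal H_Q$ and $u_c\geq0$ on $\Pi$, then either $c=0$ or
$c>0$ on $B_Q$. Letting $\beta\to0$ in \eqref{endplate}, we see that $c_a\geq0$ at
every $a\in B_Q$ which has a neighbour outside $B_Q$. By the discrete maximum
principle, $c\geq0$ on $B_Q$. Suppose that $c_a=0$ for some $a\in B_Q$. Then
\eqref{endplate} gives $c_b\geq0$ also for the neighbours $b\notin B_Q$ of $a$. By
harmonicity, $c$ vanishes at all the neighbours of $a$. Since $B_Q$ is connected,
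$c=0$ on $B_Q^+$, and the claim is proved.

Applying the claim to $c$ and $-c$, we find that $1,U_1,\dots,U_N$ are linearly
independent on $\Pi$. The claim also says that a nonzero affine function on $\RR^N$
which is nonnegative on $U(\Pi)$ is positive at every $z_a$, $a\in B_Q$. Hence the
compact set $\mathcal C=\operatorname{conv}\{z_a:a\in B_Q\}$ lies in the interior of
$\operatorname{conv}U(\Pi)$. On the other hand,
\begin{equation}\label{hull}
U(x)\in\mathcal C\qquad\text{for }x\in\der Q\setminus\Pi .
\end{equation}
Outside the boxes this follows from the choice of $r$. In the box of a plate
contained in $\Pi$, but off the plate, the second term of \eqref{uc} involves only
the endpoint of the edge which lies in $B_Q$. For every other box both endpoints lie
in $B_Q$, by \eqref{inner} or because one of them is $Q$.

\emph{Step 3: a positive kernel.}
The set of the means $\int_\Pi fU$, where $f$ runs over the bounded probability
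densities on $\Pi$, is convex and dense in $\operatorname{conv}U(\Pi)$. So the convex
hull of finitely many such means contains a neighbourhood of $\mathcal C$. Let
$e=\MM_1U$, where $1$ denotes the constant kernel. By \eqref{hull}, for a large
$\lambda$ we can choose uniformly bounded probability densities $f_x$ on $\Pi$,
depending measurably on $x\in\der Q\setminus\Pi$, such that
\[
\int_\Pi f_x(y)U(y)\,dy=U(x)+e(x)/\lambda .
\]
Put $\kappa_2(x,y)=\kappa_2(y,x)=1+\lambda f_x(y)$ for $x\notin\Pi$ and $y\in\Pi$,
and $\kappa_2=1$ elsewhere. Then $\MM_{\kappa_2}U=0$ outside $\Pi$. Lemma
\ref{algebra}(b) with $\Gamma=\Pi$ gives a bounded kernel $\kappa_3$, vanishing
outside $\Pi\times\Pi$, such that $\MM_{\kappa_3}U=\MM_{\kappa_2}U$. For small
$\ep>0$ the kernel $\kappa=\kappa_1+\ep(\kappa_2-\kappa_3)$ has a positive infimum,
and $\der_\nu U=\MM_\kappa U$.
\end{proof}

\begin{prop}\label{shield}
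There exists $k_0$ such that, for every $k\geq k_0$, there is a measurable
$\gamma:G\setminus H\to\{k^{-1/2},k^{1/2}\}$ with the following property. However
$\gamma$ is extended to an admittivity on $G$, every solution $u\in H^1(G)$ of
$\dv(\gamma\nabla u)=0$ is constant on $H$.
\end{prop}

\begin{proof}
Up to similarities there are finitely many maps $U_Q$. By Proposition \ref{passive}
and Theorem \ref{exact}, there is $k_0$ such that all of them are $k$-realizable for
$k\geq k_0$. We define $\gamma$ on each $Q\in\VV$ by such a realization, using
similar realizations for similar maps.

Let $c$ be harmonic on all of $\VV$. On each $Q\in\VV$ we replace $u_c$ by the
solution with the same Cauchy data, and on $H$ we keep the constant value of $u_c$.
Call the result $\widetilde u_c$. Since $u_c$ is smooth, traces and fluxes match
across all faces. So $\widetilde u_c\in H^1_{\rm loc}(G)$ is a solution, whatever
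$\gamma$ is on $H$. By uniqueness for the Dirichlet problem and by linearity, it is
enough to prove that for every real $f\in H^1(G)$ there is a harmonic $c$ with
$\widetilde u_c-f\in H^1_0(G)$.

Let $\mathcal D(c)=\sum w_{ab}(c_a-c_b)^2$, the sum being over all edges, and let
$\mathcal D_Q(c)$ be the sum over the edges with an endpoint in $B_Q$. Then
$\sum_Q\mathcal D_Q(c)\leq C\mathcal D(c)$. There are finitely many local
configurations, each involving a finite dimensional space. Hence, by scaling, for
$Q\in\VV$,
\begin{equation}\label{local}
\int_Q\big(|\nabla v|^2+\ell_Q^{-2}|v-c_Q|^2\big)\leq C\,\mathcal D_Q(c).
\end{equation}
This holds for $v=\II c$ with any $c$, and for $v=\widetilde u_c$ with $c$ harmonic.
The constant may depend on $k$. We shall use the standard fact that a function
$v\in H^1(G)$ with $v/\operatorname{dist}(\cdot,\der G)\in L^2(G)$ belongs to
$H^1_0(G)$.

Let $\bar f_Q$ be the mean of $f$ on $Q\in\VV$. The Poincar\'e inequality on cubes
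and on unions of two adjacent cubes gives
\[
\mathcal D(\bar f)+\sum_{Q\in\VV}\ell_Q^{-2}\int_Q|f-\bar f_Q|^2\leq C\int_G|\nabla f|^2 .
\]
Together with \eqref{local}, this shows that $\II\bar f-f\in H^1_0(G)$.

Exhaust $\VV$ by finite sets $\VV_j$, and let $c^{(j)}$ minimize $\mathcal D$ among
the functions equal to $\bar f$ outside $\VV_j$. Then $c^{(j)}$ is harmonic on
$\VV_j$ and $\mathcal D(c^{(j)})\leq\mathcal D(\bar f)$. The functions
$\II(c^{(j)}-\bar f)$ have compact support and, by \eqref{local}, are bounded in
$H^1_0(G)$. If $Q$ does not meet $H$, then $\II c=c_Q$ near the centre of $Q$, so
$c^{(j)}_Q$ is bounded. As the graph is connected, the energy bound shows that
$c^{(j)}$ is bounded at each vertex. A subsequence converges pointwise to a harmonic
$c$, with $\mathcal D(c)<\infty$ and $\II c-\II\bar f\in H^1_0(G)$. Finally
\eqref{local} gives $\widetilde u_c-\II c\in H^1_0(G)$. Adding the three
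differences, we obtain $\widetilde u_c-f\in H^1_0(G)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo1}]
Let $k'=\max\{k,1/k\}\geq k_0$, and let $\gamma$ be given by Proposition
\ref{shield} for $k'$. The function $k^{1/2}\gamma$ takes only the values $1$ and
$k$. Let $D\subset G\setminus H$ be the set where it equals $k$. Then
$\overline D\subset\om\setminus K$. An admittivity which agrees with $\gamma_D$
outside $K$ is, on $G$, a constant multiple of an extension of $\gamma$. A solution
in $H^1_{\rm loc}(\om)$ belongs to $H^1(G)$, and so it is constant on $H$, which is
a neighbourhood of $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo2}]
The solution $u$ of \eqref{neumann} for $\gamma_D$ has $\nabla u=0$ near $K$. Hence
$\gamma\nabla u=\gamma_D\nabla u$ for every admittivity $\gamma$ as in (a), and $u$
is also the unique solution of \eqref{neumann} for $\gamma$. This proves (a). For
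(b), choose $K$ with $|\om\setminus K|<\eta$, and take $D_1=D$ and $D_2=D\cup K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo3}]
Apply Theorem \ref{teo1} to $\om=\{|x|<2\}$ and $K=\{|x|\leq1\}$, and let $k_*=k_0$.
Put $\gamma=k$ on $\bigcup_{j\geq0}2^jD$ and $\gamma=1$ elsewhere. For each
$j\geq0$, the function $\gamma(2^jx)$ agrees with $\gamma_D$ in $\om\setminus K$. So
an entire solution is constant on $\{|x|\leq2^j\}$ for every $j$.
\end{proof}

\section{Appendix}\label{sec6}

\begin{proof}[Proof of Proposition \ref{approx}]
We extend $U$ to a compactly supported element of $W^{2,p}(\RR^n;\RR^N)$.

\emph{Step 1: reduction to maps harmonic near $\der P$.}
Since $1,U_1,\dots,U_N$ are independent on $\der P$, there are $\beta$ and $\phi$ as
in Lemma \ref{algebra}(a) which are smooth and supported in the open faces of $P$.
So there are maps $\psi_{b,\omega}\in C_c^\infty(\RR^n;\RR^N)$, linear in
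$(b,\omega)$ and vanishing on $\der P$, such that
$\df_P(U+\psi_{b,\omega})=(b,\omega)$. Let $\Phi$ be the fundamental solution of
$\Delta$, let $O_t=\{\operatorname{dist}(\cdot,\der P)<t\}$, and put
\[
H_tV=V-\Phi*(\chi_{O_t}\Delta V).
\]
For $V\in W^{2,p}$ this map is harmonic in $O_t$. By the Calder\'on--Zygmund
inequality it tends to $V$ in $W^{2,p}_{\rm loc}$ as $t\to0$. Therefore
\[
(b,\omega)\mapsto\df_P\big(H_t(U+\psi_{b,\omega})\big)
\]
is a polynomial map of degree at most two which converges to the identity as
$t\to0$. For small $t$ it has a zero, and this zero can be taken to tend to $0$.

We have thus approximated $U$ in $W^{2,p}_{\rm loc}$ by maps which are balanced on
$P$ and harmonic near $\der P$. By Lemma \ref{open} they are eventually passive. So
we may assume that $U$ itself is harmonic near $\der P$.

Choose concentric cubes $P^-\subsetneq P\subsetneq P'\subsetneq P^+$ such that $U$
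is harmonic near the closure of the shell $A=P^+\setminus P^-$. By Green's formula
$U$ is balanced on $P^-$. By Lemma \ref{open} it is passive on $P^-$, with some
kernel $\kappa$, if $P^-$ is close enough to $P$.

\emph{Step 2: a finite circuit.}
This step follows the idea of \cite{CS}. For a conductivity $\gamma$ on $P^+$, let
$W_\gamma$ be the vector of solutions in $P^+$ with $W_\gamma=U$ on $\der P^+$. We
claim that $\|W_\gamma-U\|_{H^1(A)}$ can be made arbitrarily small with a positive
piecewise constant $\gamma$ equal to $1$ on $A$. Below, $u$ denotes any component of
$U$. The conductivity will not depend on the component.

Let $\kappa_L=\min\{\kappa,L\}$. By dominated convergence,
$\MM_{\kappa_L}u\to\der_\nu u$ in $L^2(\der P^-)$ as $L\to\infty$. Divide $\der P^-$
into congruent $(n-1)$-dimensional cubes $T_i$ of side $\ep$ and centres $x_i$. Let
$S_i\subset T_i$ be the concentric cubes of side $\ep/2$, and put
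\[
c_{ij}=\int_{T_i}\int_{T_j}\kappa_L>0,\qquad
I_i=\sum_{j\neq i}c_{ij}\big(u(x_i)-u(x_j)\big),\qquad
g=\sum_i\frac{I_i}{|S_i|}\chi_{S_i}.
\]
Then $I_i=\int_{T_i}\MM_{\kappa_L}u+O(L\ep|T_i|)$. So, as $\ep\to0$ with $L$ fixed,
$g$ is bounded and tends to $\MM_{\kappa_L}u$ weakly in $L^2$, hence strongly in
$H^{-1/2}(\der P^-)$. Using a cutoff in each $T_i$, we also find a function $v_0$ on
$\der P^-$ with $v_0=u(x_i)$ on $S_i$, $|v_0-u|\leq C\ep$, and Lipschitz constant at
most $C$. Thus $v_0\to u$ in $H^{1/2}(\der P^-)$.

Given $\eta>0$, we can therefore fix $L$ and then $\ep$ so that there are
$v\in H^1(A)$ and a divergence free $J\in L^2(A;\RR^n)$ with
\[
v=u\text{ on }\der P^+,\qquad v=v_0\text{ and }J\cdot\nu=g\text{ on }\der P^-,
\]
\[
\|v-u\|_{H^1(A)}+\|J-\nabla u\|_{L^2(A)}\leq\eta .
\]
Here $\nu$ is the outer normal of $P^-$.

Inside $P^-$ we place disjoint small closed boxes $R_{ij}$, one for each pair $i<j$.
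We then choose connected polyhedral Lipschitz domains $C_i\subset P^-$ with disjoint
closures. We require that $\overline{C_i}$ meet $\der P^-$ exactly in $S_i$, that
$\overline{C_i}$ and $\overline{C_j}$ meet $R_{ij}$ exactly in two opposite faces,
and that there be no other contacts. One obtains $C_i$ by thickening a tree of
polygonal arcs. These trees can be taken disjoint because $n\geq3$, and this is the
only essential use of that assumption in the paper.

On $R_{ij}$ let $\gamma$ be the constant which gives the conductance $c_{ij}$
between the two distinguished faces. Let $\gamma=\lambda$ on the sets $C_i$, and
$\gamma=1/\lambda$ on the rest $Z$ of $P^-$. Extend $v_0$ to a Lipschitz function
$v$ on $P^-$ which equals $u(x_i)$ on $C_i$ and is affine on each $R_{ij}$. Put
$J=\gamma\nabla v$ on the boxes and $J=0$ on $Z$. The total flux of $J$ entering
$C_i$ from the boxes is $I_i=\int_{S_i}g$. By solving a Neumann problem in each
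$C_i$, we can therefore complete $J$ to a divergence free field in $L^2(P^+)$.
Neither $v$ nor $J$ depends on $\lambda$.

Let $w$ be the component of $W_\gamma$ corresponding to $u$. Since
$w-v\in H^1_0(P^+)$, we have
$\int\gamma|\nabla(w-v)|^2=\int(J-\gamma\nabla v)\cdot\nabla(w-v)$. The
Cauchy--Schwarz inequality then gives the Prager--Synge bound \cite{PS}
\[
\int_{P^+}\gamma|\nabla(w-v)|^2\leq\int_{P^+}\gamma^{-1}|J-\gamma\nabla v|^2
\leq\eta^2+\frac1\lambda\Big(\sum_i\int_{C_i}|J|^2+\int_Z|\nabla v|^2\Big).
\]
Taking $\lambda$ large, we get $\|w-u\|_{H^1(A)}\leq C\eta$, and the claim is proved.

The map $W_\gamma-U$ is harmonic in $A$. By interior estimates, for every
$\delta'>0$ we obtain a positive piecewise constant $\gamma_0$, equal to $1$ on $A$,
with
\[
\|W_{\gamma_0}-U\|_{W^{2,p}(P'\setminus P)}\leq\delta' .
\]

\emph{Step 3: two phases.}
Let $k$ be any number so large that the values of $\gamma_0$ lie in
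$[k^{-1/2},k^{1/2}]$. We use the following classical facts from homogenization
\cite[Chapters 1 and 2]{Al}. Every scalar constant in this interval is an $H$-limit
of conductivities taking only the values $k^{\pm1/2}$. Moreover, $H$-convergence is
local, and it implies weak $H^1$ convergence of the solutions of a Dirichlet problem.

Let $P^-\subset P_1\subset P_2\subset\cdots$ be concentric cubes which exhaust the
interior of $P$, and put $P_0=\emptyset$. We obtain $\gamma_j$ from $\gamma_{j-1}$ by
replacing $\gamma_0$, on $P_j\setminus P_{j-1}$, with a term of a sequence with
values $k^{\pm1/2}$ which $H$-converges to it. The corresponding solutions are
harmonic in $P^+\setminus P_j$ and converge weakly to $W_{\gamma_{j-1}}$. By interior
estimates, we can choose the term so that
\[
\|W_{\gamma_j}-W_{\gamma_{j-1}}\|_{W^{2,p}(P'\setminus P)}\leq2^{-j}\delta' .
\]
The $\gamma_j$ converge a.e.\ to a conductivity $\gamma$ which takes the values
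$k^{\pm1/2}$ in $P$ and equals $1$ outside $P$. Hence $W_{\gamma_j}\to W_\gamma$ in
$H^1(P^+)$, and $\|W_\gamma-U\|_{W^{2,p}(P'\setminus P)}\leq2\delta'$.

Let $E$ be an extension of $(W_\gamma-U)|_{P'\setminus P}$ to $\RR^n$ with
$\|E\|_{W^{2,p}}\leq C\delta'$. Since $W_\gamma$ solves the equation across
$\der P$, its trace and its flux from inside $P$ are those from outside, namely
$U+E$ and $\der_\nu(U+E)$. So $U+E$ is $k$-realizable on $P$, and it remains to take
$\delta'=\delta/C$.
\end{proof}

\end{document}
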